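\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\W}{\mathcal W}
\newcommand{\NN}{\mathcal N}
\newcommand{\M}{\mathcal M}
\newcommand{\kk}{\mathbf k}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}
\title{Global existence and full convergence of the conformal Willmore flow of embedded spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a gradient flow of the Willmore functional deforms embedded spheres of arbitrarily large energy into round spheres. The flow is the conformal Willmore flow of Crane, Pinkall and Schr\"oder, which evolves the mean curvature half-density. If the initial sphere is mean convex, the flow stays smooth and mean convex for all time and converges exponentially fast. For an arbitrary embedded sphere it has a global weak solution, and every weak solution becomes a smooth flow of convex surfaces after finite time and converges in the same way. No smallness, symmetry or energy bound is assumed. The proofs rest on a result of independent interest: for every metric on $\Sp$, the first positive Dirac eigenvalue is simple over the quaternions and its eigenspinors have no zeros.
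\end{abstract}
\noindent MSC-codes: 53E40, 53C27, 53C42, 58J50, 35B40

\section{Introduction and main results}

The subject of this article is the conformal Willmore flow
\begin{equation}\label{CWF}
\partial_t\big(H_{f_t}\,|df_t|\big)=-\big(H_{f_t}-\overline{H}_{f_t}\big)\,|df_t|
\end{equation}
for families of conformal immersions $f_t:\Sp\to\R^3$. Here $H_f$ is the mean of the principal curvatures, $\overline H_f$ is its average with respect to the induced area $\mu_f$, and $|df|$ is the conformal factor, so that $f^*g_{\rm euc}=|df|^2g_{\Sp}$. We call $U_f:=H_f|df|$ the \emph{potential} of $f$. It is unchanged by orientation preserving similarities of $\R^3$, and the Willmore functional is its squared norm:
\[
\W(f)=\int_{\Sp}H_f^2\,d\mu_f=\|U_f\|_{L^2(\Sp)}^2 .
\]
Equation \eqref{CWF} is the gradient flow of $\frac12\W$ when a variation of $f$ is measured by the $L^2$-norm of the variation of $U_f$. Crane, Pinkall and Schr\"oder \cite{CPS13} introduced it as an algorithm for smoothing surfaces. We know of no earlier theorem on its long-time behaviour.

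The basic question about any Willmore flow is whether it carries a surface far from equilibrium to a minimizer. For the classical flow, Simonett \cite{Si} proved convergence near round spheres, and Kuwert and Sch\"atzle \cite{KS} proved it for all spheres with $\W\le8\pi$. Blatt \cite{Bl} showed that it fails for certain immersed spheres of slightly larger energy. Convergence is also known for tori of revolution with $\W\le 8\pi$ \cite{DMSS} and for Hopf tori in $\mathbb S^3$ \cite{AJ}. For spheres with $\W\le12\pi$, M\"ader-Baumdicker and Seidel \cite{MS} glued pieces of the flow into regular homotopies of controlled energy.

Jakob \cite{J} changed the metric in which the gradient is taken. His M\"obius-invariant Willmore flow divides the classical velocity by $|A^0|^4$, where $A^0$ is the tracefree second fundamental form. He proved global existence and full convergence near Clifford tori and near umbilic-free local minimizers.

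Each of these convergence theorems assumes closeness to a critical point, a symmetry which reduces the flow to curves, or the bound $8\pi$. We take up the idea of changing the metric, and show that for the metric behind \eqref{CWF} none of these assumptions is needed on embedded spheres.

An \emph{Alexandrov immersion} of $\Sp$ is one which extends to an immersion of the closed $3$-ball. Embedded and Alexandrov immersed spheres are always smooth, conformally parametrized and oriented by the outer normal.

\begin{theorem}[Full Convergence Theorem I]\label{T1}
Let $f_0:\Sp\to\R^3$ be an embedding with $H\ge0$, or an Alexandrov immersion with $H>0$. Then \eqref{CWF} has a smooth solution $\{f_t\}_{t\ge0}$ starting at $f_0$, unique up to time-dependent similarities. For $t>0$, each $f_t$ is an Alexandrov immersion with $H>0$. For a suitable choice of the similarities, $f_t$ converges exponentially fast in every $C^k$-norm to a conformal parametrization of a round sphere.
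\end{theorem}

This covers all convex surfaces. It also covers mean convex dumbbells with thin necks, which pinch off under mean curvature flow.

To treat all embedded spheres, we regard \eqref{CWF} as an equation for the potential alone. Let $D$ be the Dirac operator of the round sphere, acting on quaternion-valued functions; see \eqref{Dirac} below. Dimensions of its eigenspaces, and of those of $D-U$, are counted over the quaternions $\HH$. A smooth function $U$ is the potential of a possibly branched conformal immersion exactly when $\ker(D-U)\ne0$. We list the eigenvalues of $D-U$ as
\[
\dots\le\lambda_{-2}(U)\le\lambda_{-1}(U)\le\lambda_1(U)\le\lambda_2(U)\le\dots,
\]
continuously in $U\in C^0(\Sp)$ and so that $\lambda_{\pm1}(0)=\pm1$. Put
\begin{align*}
\Gamma&:=\{U\in C^\infty(\Sp):\lambda_1(U)=0\},\\
\NN(U)&:=\big\{\pm(|\psi_1|^2+\dots+|\psi_r|^2):\ r\in\mathbb N,\ \psi_1,\dots,\psi_r\in\ker(D-U)\big\}.
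\end{align*}
The set $\Gamma$ is a Lipschitz hypersurface, and we shall see that it contains the potential of every embedded sphere. It is smooth on the part $\Gamma'$ where $\dim\ker(D-U)=1$. There $U$ determines the surface up to similarity, $\NN(U)$ is the normal line of $\Gamma$, and \eqref{CWF} says that $\partial_tU$ is the tangential part of $-U$.

\begin{definition}\label{weak}
A \emph{weak solution} of \eqref{CWF} is a curve $U:[0,\infty)\to\Gamma$, locally Lipschitz in every Sobolev space $H^s$, such that $\partial_tU+U\in\NN(U)$ for almost every $t$.
\end{definition}

\begin{theorem}[Full Convergence Theorem II]\label{T2}
Let $f_0:\Sp\to\R^3$ be any embedding.
\begin{itemize}
\item[1)] There is a weak solution with $U(0)=U_{f_0}$.
\item[2)] Along every such weak solution the Willmore energy is non-increasing. After a finite time, $U(t)$ is the potential of a smooth solution of \eqref{CWF} by strictly convex embedded spheres, which converges as in Theorem \ref{T1} to a round sphere.
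\item[3)] If $\W(f_0)<16\pi$, the weak solution is unique, and it is given for all $t\ge0$ by a smooth family of possibly branched conformal immersions solving \eqref{CWF}.
\end{itemize}
\end{theorem}

The next theorem takes the place of a maximum principle. It keeps mean convex solutions immersed, and it forces every bubble of a weak solution to be round.

\begin{theorem}[Simplicity Theorem]\label{T3}\
\begin{itemize}
\item[1)] For every smooth metric on $\Sp$, the first positive eigenvalue of the Dirac operator has multiplicity one over $\HH$, and its eigenspinors have no zeros.
\item[2)] For every smooth function $V>0$ on $\Sp$ there is exactly one conformal Alexandrov immersion, up to orientation preserving similarities, whose potential is a positive constant multiple of $V$.
\end{itemize}
\end{theorem}

The remaining danger is that the surface splits into several round spheres as $t\to\infty$. We exclude this by a one-sided \L ojasiewicz inequality, Proposition \ref{Loj}. This strategy is due to Brendle \cite{Br}, who used it for the Yamabe flow. There the bubbles are positive functions, which fixes the sign of their interaction. Here they are spinors with arbitrary phases, and the sign comes from the condition $\lambda_1(U)=0$. Bubble decompositions for the critical nonlinear Dirac equation go back to Isobe \cite{Is}.

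\begin{remark}\
\begin{itemize}
\item[1)] The theorems concern the flow \eqref{CWF}, and say nothing about the classical or the M\"obius-invariant flow. We do not claim that embeddedness is preserved. In Theorem \ref{T2}, branch points are not excluded at intermediate times. Above $16\pi$ a weak solution may also leave $\Gamma'$ during a bounded time interval. It then determines the potential but not a single surface, and we do not prove uniqueness.
\item[2)] Jakob's metric cannot serve for all embedded spheres, even if his equation is multiplied by $|A^0|^4$. On a sphere of revolution let $s$ be arclength from a pole, $r$ the distance to the axis, and $d$ the meridian curvature minus the other principal curvature. The Codazzi equation is $(r^2d)'=2r^2H'$. A bounded velocity would give $(rH')'=O(r|d|)$. Hence $\sup_{[0,s]}|d|\le Cs^2\sup_{[0,s]}|d|$ for small $s$, so $d=0$ near the pole, and then everywhere by ODE uniqueness. Thus only round spheres of revolution can occur in a smooth solution.
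\end{itemize}
\end{remark}

\section{Preparations for the proofs of Theorems \ref{T1}--\ref{T3}}

We identify $\R^3$ with ${\rm Im}\,\HH$. Let $x$ be the position vector of $\Sp$, let $e_1,e_2$ be a local orthonormal frame with $e_1e_2=x$, and let $\partial_i$ be the derivative along $e_i$. Integrals and the norms $\|\cdot\|_p$ refer to the round metric unless a measure is shown. Spinors are functions $\Sp\to\HH$, with $(\phi,\psi):=\int\bar\phi\psi$ and $\langle\phi,\psi\rangle:={\rm Re}\,(\phi,\psi)$. The Dirac operator is
\begin{equation}\label{Dirac}
D\psi:=\psi+x\,(e_1\partial_1\psi+e_2\partial_2\psi).
\end{equation}
It is elliptic and self-adjoint, commutes with right multiplication by constants, and satisfies
\begin{equation}\label{alg}
D(x\psi)=-xD\psi,\qquad D(D-1)=-\Delta .
\end{equation}
Its eigenvalues are $\pm1,\pm2,\dots$, and $\ker(D-1)$ consists of the constants. We give $X:=W^{1,4/3}$ the norm $\|D\psi\|_{4/3}$. By Sobolev's inequality,
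\begin{equation}\label{Sob}
\|\psi\|_4\le C_0\|D\psi\|_{4/3}.
\end{equation}
A \emph{tuple} is a map $\psi:\Sp\to\HH^r$. Operators act on its components, and $|\psi|^2=\sum|\psi_l|^2$. Diagonalizing a Hermitian matrix shows that one can take $r=\dim\ker(D-U)$ in the definition of $\NN(U)$. In particular $\NN(U)$ is closed.

We recall the spinor representation \cite{KPP,CPS11}. Every conformal immersion $f:\Sp\to\R^3$ has a nowhere vanishing spinor $\psi$, unique up to sign, with
\begin{equation}\label{rep}
df=\bar\psi\,dx\,\psi,\qquad |df|=|\psi|^2,\qquad D\psi=U_f\,\psi .
\end{equation}
Conversely, if $U$ is real and $0\neq\psi\in\ker(D-U)$, then $\bar\psi\,dx\,\psi$ is closed. It integrates to a conformal map with potential $U$, branched exactly at the zeros of $\psi$. Multiplying $\psi$ on the right by a constant rotates and dilates $f$. Equation \eqref{CWF} becomes
\begin{equation}\label{ODE}
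\partial_tU=-U+\overline H\,|\psi|^2,\qquad \overline H=\frac{\int U|\psi|^2}{\int|\psi|^4}.
\end{equation}
Let $\nu=\tilde e_1\tilde e_2$ be the normal of $f$, where $\tilde e_1,\tilde e_2$ is an orthonormal frame of the surface, and put $D_f\phi:=\nu(\tilde e_1\partial_{\tilde e_1}\phi+\tilde e_2\partial_{\tilde e_2}\phi)=-df\wedge d\phi/d\mu_f$. The product rule gives
\begin{equation}\label{prod}
(D-U_f)(\psi\phi)=|\psi|^2\,\psi\,D_f\phi .
\end{equation}
In particular, $D_f$ is symmetric in $L^2(\mu_f)$.

By first order perturbation theory along segments, each $\lambda_j(U)$ is non-increasing in $U$ and $1$-Lipschitz for the supremum norm. Near $\Gamma'$, the eigenvalue $\lambda_1$ and its eigenline depend smoothly on $U\in H^s$, $s\ge2$, and the $L^2$-gradient of $\lambda_1$ is $-|\psi|^2/\|\psi\|_2^2$. So \eqref{ODE} is a smooth ordinary differential equation on $\Gamma'$.

Let $g$ be an orientation preserving M\"obius transformation of $\Sp$, with spinor $\gamma$ and conformal factor $b=|\gamma|^2=U_g$. Put $T_g\phi:=\gamma\,(\phi\circ g)$. Then \eqref{prod} gives $DT_g\phi=b\,T_gD\phi$. Thus $T_g$ is an isometry of $L^4$ and of $X$, and it maps $\ker(D-U)$ onto $\ker(D-b\,U\circ g)$. The map $U\mapsto b\,U\circ g$ is an isometry of $L^2$. It preserves the dimension of the kernel and the group is connected, so it preserves $\Gamma$ and maps weak solutions to weak solutions.

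Up to constant unit factors on the right, the spinors $\gamma$ are the \emph{bubbles}
\[
\gamma_p=\sqrt{1-|p|^2}\;\frac{1+xp}{|x-p|^2},\qquad b_p:=|\gamma_p|^2=\frac{1-|p|^2}{|x-p|^2},\qquad p\in\R^3,\ |p|<1 .
\]
We have $\|b_p\|_2^2=4\pi$ and $\ker(D-b_p)=\gamma_p\HH$. The M\"obius group acts on the parameter $p$ by isometries of the hyperbolic distance $d$. With $\varepsilon(p,p'):=1/\cosh(d(p,p')/2)$,
\begin{equation}\label{inter}
|(\gamma_p,D\gamma_{p'})|\ge2\pi\,\varepsilon(p,p'),\qquad 
\int b_pb_{p'}\le C\,\varepsilon(p,p')^2\log\frac2{\varepsilon(p,p')} .
\end{equation}
Indeed, by invariance we may take $p'=0$, so that $\varepsilon^2=1-|p|^2$. The first inequality then follows from ${\rm Re}(1+xp)\ge\frac12|x-p|^2$. The second follows from $\int b_p=\frac{2\pi\varepsilon^2}{|p|}\log\frac{1+|p|}{1-|p|}$.

We shall use the following three published results.
\begin{itemize}
\item[(A)] The Pl\"ucker inequality of Ferus, Leschke, Pedit and Pinkall \cite{FLPP}, for genus $0$ and degree $-1$: every smooth real $U$ satisfies $\|U\|_2^2\ge4\pi(\dim\ker(D-U))^2$.
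\item[(B)] Solimini's theorem \cite{So}: a bounded sequence in $\dot W^{1,4/3}(\R^2)$ tends to $0$ in $L^4$ if it tends weakly to $0$ after every sequence of translations and norm preserving dilations. Stereographic projection preserves $\|\xi\|_4$ and $\|D\xi\|_{4/3}$, by \eqref{prod}. Hence, if $\xi_n$ is bounded in $X$ and $T_{g_n}\xi_n\rightharpoonup0$ for every sequence $g_n$, then $\|\xi_n\|_4\to0$.
\item[(C)] The theorem of Hijazi and Montiel \cite{HM}: if a compact spin $3$-manifold has non-negative scalar curvature and its boundary has $H>0$, then the first positive Dirac eigenvalue of $H^2$ times the boundary metric is at least $1$.
\end{itemize}

We write $U=U^+-U^-$ for the positive and negative parts, and put $\delta_0:=1/(2C_0)$.

\begin{lemma}\label{BS}
Let $U\in\Gamma$. Then $\|U^+\|_2>\delta_0$. If $\|U^-\|_2\le\delta_0$, then $A:=D+U^-$ has an inverse $L^{4/3}\to L^4$ of norm at most $2C_0$, and
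\begin{equation}\label{BSineq}
\langle A^{-1}U^+\phi,\,U^+\phi\rangle\le\int U^+|\phi|^2\qquad\text{for all }\phi\in L^2 .
\end{equation}
\end{lemma}
\begin{proof}
If $V$ is continuous and $\|V\|_2\le\delta_0$, then \eqref{Sob} and a Neumann series invert $D-sV$ for all $s\in[0,1]$, with the stated bound. Hence $\lambda_{-1}(V)<0<\lambda_1(V)$. Since $\lambda_1(U^+)\le\lambda_1(U)=0$, this proves everything except \eqref{BSineq}.

Suppose the compact self-adjoint operator $\sqrt{U^+}A^{-1}\sqrt{U^+}$ has an eigenvalue $1/s>1$. Then $\lambda_j(sU^+-U^-)=0$ for some $j$, and $j\ge1$ because $\lambda_{-1}(-U^-)<0$. By monotonicity, $\lambda_1(s'U^+-U^-)=0$ for every $s'\in[s,1]$. So all the numbers $1/s'$ are eigenvalues, which is impossible for a compact operator.
\end{proof}

\begin{lemma}\label{nozero}
Let $U\ge0$ be smooth, and suppose that $\langle D^{-1}U\phi,U\phi\rangle\le\int U|\phi|^2$ for all smooth $\phi$. Then no non-trivial solution of $D\psi=U\psi$ has a zero, and $\dim\ker(D-U)\le1$.
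\end{lemma}
\begin{proof}
The operator $K:=\sqrt U D^{-1}\sqrt U$ satisfies $K\le1$. It anticommutes with $x$ by \eqref{alg}, so $\|K\|\le1$ on $L^2$.

Let $D\psi=U\psi$ and $\psi(x_0)=0$. Fix a unit imaginary quaternion $\kk$ and put $\psi_\pm:=\frac12(\psi\mp x\psi\kk)$. Then
\[
x\psi_\pm=\pm\psi_\pm\kk,\qquad D\psi_\pm=U\psi_\mp,\qquad \psi_\pm(x_0)=0 .
\]
For a function $\zeta$ with values in $\R+\R\kk$, the relations $xe_1=e_2$ and $xe_2=-e_2x$ give
\[
D(\psi_\pm\zeta)=U\psi_\mp\zeta+e_2\psi_\pm(\partial_1\zeta\mp\kk\,\partial_2\zeta).
\]
Let $\zeta$ be a stereographic coordinate with its pole at $x_0$, oriented so that $\partial_1\zeta=\kk\,\partial_2\zeta$. Away from $x_0$ we obtain
\begin{gather}
D(\psi_+\zeta)=U\psi_-\zeta,\qquad D(\psi_-\bar\zeta)=U\psi_+\bar\zeta,\label{z1}\\
D(\psi_-\zeta)=U\psi_+\zeta+2e_2\psi_-\partial_1\zeta.\label{z2}
\end{gather}
All products in \eqref{z1} are bounded, because $\psi(x_0)=0$. Hence \eqref{z1} holds on all of $\Sp$ in the sense of distributions.

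Put $u_\pm:=\sqrt U\psi_\pm\zeta$. The first equation in \eqref{z1} says that $Ku_-=u_+$, so $\|u_+\|_2\le\|u_-\|_2$. The second gives the reverse inequality, since $|\bar\zeta|=|\zeta|$. Thus $\langle(1-K^2)u_-,u_-\rangle=0$. As $1-K^2\ge0$, it follows that $Ku_+=K^2u_-=u_-$.

On the open set $\{U>0\}\setminus\{x_0\}$ this means $D^{-1}(U\psi_+\zeta)=\psi_-\zeta$. Applying $D$ and comparing with \eqref{z2}, we get $\psi_-=0$ there, and then $U\psi_+=D\psi_-=0$. So $D\psi=U\psi$ vanishes identically, and $\psi=0$.

We have shown that evaluation at any point maps $\ker(D-U)$ injectively into $\HH$. This proves both assertions.
\end{proof}

\begin{lemma}\label{emb}
The potential of every embedded sphere lies in $\Gamma'$.
\end{lemma}
\begin{proof}
We first show that the kernel is one-dimensional, using the flat case of the spinorial Reilly formula. By \eqref{prod} we must show that $D_f\phi=0$ forces $\phi$ to be constant.

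Let $\mathcal D=\mathbf i\,\partial_{y_1}+\mathbf j\,\partial_{y_2}+\kk\,\partial_{y_3}$ on $\R^3$, so that $\mathcal D^2=-\Delta$, and put
\[
\Phi(y):=-\mathcal D\int\frac{\nu\phi}{4\pi|y-f|}\,d\mu_f .
\]
We use the classical properties of the single layer potential. The function $\Phi$ is smooth up to the surface from both sides, and its boundary values satisfy $\Phi_{\rm in}-\Phi_{\rm out}=\phi$. Off the surface $\mathcal D\Phi=0$, and $\Phi=O(|y|^{-2})$ at infinity.

On either side of the surface, $\mathcal D\Phi=0$ reads $\partial_\nu\Phi=D_f\Phi$. Since $\Phi$ is harmonic and $D_f$ is symmetric, Green's formula gives, with products in $L^2(\mu_f)$,
\[
\int_{\R^3\setminus f(\Sp)}|\nabla\Phi|^2\,dy
=\langle D_f\Phi_{\rm in},\Phi_{\rm in}\rangle-\langle D_f\Phi_{\rm out},\Phi_{\rm out}\rangle
=\langle D_f\phi,\Phi_{\rm in}+\Phi_{\rm out}\rangle=0 .
\]
So $\phi$ is constant.

By Alexander's theorem \cite{Al} the surface is smoothly isotopic to the unit sphere. Conformal parametrizations can be chosen continuously in $C^\infty$ along the isotopy \cite{ES}. Along the resulting path of potentials exactly one $\lambda_j$ vanishes at each time, so $j$ is constant. At the round end the potential is some $b_p$, and $j=1$.
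\end{proof}

We turn to the construction of weak solutions.

\begin{lemma}\label{est}
Let $U$ be smooth, and let $\psi$ be a tuple with $D\psi_l=(U+\mu_l)\psi_l$ for real constants $|\mu_l|\le1$. Then, for all integers $s\ge0$ and with constants independent of $r$,
\begin{align}
\|\psi\|_\infty^2&\le C\,(1+\|U\|_\infty)\,\|\psi\|_4^2,\label{e1}\\
\big\||\psi|^2\big\|_{H^{s+1}}&\le C(s,\|U\|_\infty)\,(1+\|U\|_{H^s})\,\|\psi\|_4^2.\label{e2}
\end{align}
\end{lemma}
\begin{proof}
The elliptic and interpolation estimates below hold for functions with values in any Hilbert space. We have $\|\psi\|_{W^{1,4}}\le C(1+\|U\|_\infty)\|\psi\|_4$, and the Gagliardo--Nirenberg inequality $\|\psi\|_\infty^2\le C\|\psi\|_{W^{1,4}}\|\psi\|_4$ gives \eqref{e1}. Next,
\[
\|\psi\|_{H^{s+1}}\le C(1+\|U\|_\infty)\|\psi\|_{H^s}+C\|U\|_{H^s}\|\psi\|_\infty .
\]
Interpolate $\|\psi\|_{H^s}$ between $H^{s+1}$ and $L^2$, and use $\||\psi|^2\|_{H^{s+1}}\le C\|\psi\|_\infty\|\psi\|_{H^{s+1}}$. This gives \eqref{e2}.
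\end{proof}

\begin{lemma}\label{tan}
Let $U(t)$ be a curve in $\Gamma$ which is locally Lipschitz in $H^2$. Then $\partial_tU$ is $L^2$-orthogonal to $\NN(U)$ for almost every $t$. In particular, a weak solution with $\partial_tU=-U\pm|\psi|^2$ satisfies almost everywhere
\begin{equation}\label{energy}
\frac d{dt}\|U\|_2^2=-2\|\partial_tU\|_2^2,\qquad \|\psi\|_4^2\le\|U\|_2,
\end{equation}
and it solves \eqref{ODE} on every time interval which it spends in $\Gamma'$.
\end{lemma}
\begin{proof}
For almost every $t$ the derivative exists, and there are times $t_n\to t$, $t_n\ne t$, at which the kernel has the same dimension as at $t$. These kernels converge to $\ker(D-U(t))$. Given $\phi$ in the latter, choose $\phi_n\in\ker(D-U(t_n))$ with $\phi_n\to\phi$. Then
\[
\int(U(t_n)-U(t))\,\bar\phi_n\phi=(D\phi_n,\phi)-(\phi_n,D\phi)=0 .
\]
Dividing by $t_n-t$ gives $\int\partial_tU\,|\phi|^2=0$. The other assertions follow at once.
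\end{proof}

\begin{proposition}\label{exist}
Every $U_0\in\Gamma'$ is the initial value of a weak solution.
\end{proposition}
\begin{proof}
We approximate $\Gamma$ by level sets of a smoothed eigenvalue counting function. Let $\theta$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$, with $\theta'>0$ on $(-1,1)$ and $\theta(0)=\frac12$. For small $\tau>0$ put
\[
F_\tau(U):=\sum_{j\ge1}\theta(-\lambda_j(U)/\tau)-\sum_{j\le-1}\big(1-\theta(-\lambda_j(U)/\tau)\big).
\]
Locally this is a constant plus the trace of a smooth function of a finite Hermitian matrix, which depends smoothly on $U$. So $F_\tau$ and its $L^2$-gradient
\[
n_\tau(U)=\tau^{-1}\sum_j\theta'(-\lambda_j(U)/\tau)\,|\phi_j|^2
\]
are smooth on $H^s$, $s\ge2$. Here the $\phi_j$ are orthonormal eigenspinors. We have $F_\tau(U_0)=\frac12$ for small $\tau$. On the level set $\{F_\tau=\frac12\}$ we have $n_\tau\ne0$ and $|\lambda_1|<\tau$.

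Let $U_\tau$ solve
\[
\partial_tU_\tau=-U_\tau+\frac{\langle U_\tau,n_\tau\rangle}{\|n_\tau\|_2^2}\,n_\tau,\qquad U_\tau(0)=U_0 .
\]
This equation preserves $F_\tau$, and $\frac d{dt}\|U_\tau\|_2^2=-2\|\partial_tU_\tau\|_2^2$. Its last term is $\pm|\psi|^2$ for a tuple as in Lemma \ref{est}, with $|\mu_l|<\tau$ and $\|\psi\|_4^2\le\|U_0\|_2$. By \eqref{e1} and Gronwall's lemma, $\|U_\tau\|_\infty$ is bounded on bounded time intervals, uniformly in $\tau$. By \eqref{e2} the same holds for all $H^s$-norms of $U_\tau$ and $\partial_tU_\tau$. So $U_\tau$ is global. Along a sequence $\tau\to0$ it converges, locally uniformly in every $H^s$, to a locally Lipschitz curve $U$ in $\Gamma$.

Fix $t$. The eigenspaces of $D-U_\tau(t)$ with eigenvalues in $(-\tau,\tau)$ lie in a spectral subspace converging to $\ker(D-U(t))$. Hence
\begin{equation}\label{dist}
{\rm dist}_{L^2}\big(\partial_tU_\tau(t)+U_\tau(t),\ \NN(U(t))\big)\to0 .
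\end{equation}
By Lemma \ref{tan}, $\langle\partial_tU_\tau+U_\tau,\partial_tU\rangle\to0$ for almost every $t$. Dominated and weak convergence give $\int_0^T\langle\partial_tU+U,\partial_tU\rangle\,dt=0$. Therefore
\[
2\int_0^T\|\partial_tU\|_2^2\,dt=\|U_0\|_2^2-\|U(T)\|_2^2=\lim_{\tau\to0}2\int_0^T\|\partial_tU_\tau\|_2^2\,dt .
\]
So $\partial_tU_\tau\to\partial_tU$ strongly in $L^2([0,T]\times\Sp)$. A subsequence converges in $L^2(\Sp)$ for almost every $t$, and \eqref{dist} shows that $U$ is a weak solution.
\end{proof}

\begin{proposition}\label{Loj}
Let $U_n\in\Gamma$ be bounded in $L^2$, and let $U_n-h_n\in\NN(U_n)$ with $\|h_n\|_2\to0$. Along a subsequence there are an integer $m\ge1$, a constant $C$, and points $p_{1,n},\dots,p_{m,n}$ whose mutual hyperbolic distances tend to $\infty$, such that
\[
\Big\|U_n-\sum_{i=1}^mb_{p_{i,n}}\Big\|_2\to0,\qquad \|U_n\|_2^2\to4\pi m,\qquad \|U_n\|_2^2\le4\pi m+C\|h_n\|_2^2 .
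\]
\end{proposition}
\begin{proof}
We pass to subsequences freely and often omit the index $n$. Write $U=\pm|\psi|^2+h$. By (A) we may take the length $r$ of the tuple $\psi$ to be fixed. The minus sign would give $\|U^+\|_2\le\|h\|_2$, contrary to Lemma \ref{BS}. So, with $G(\psi):=|\psi|^2\psi$,
\[
U=|\psi|^2+h,\qquad \|U^-\|_2\le\|h\|_2,\qquad D\psi=G(\psi)+h\psi .
\]
The tuples $\psi_n$ are bounded in $X$ and do not tend to $0$ in $L^4$. All these properties are M\"obius invariant. Let
\[
\M:=\{\gamma_pa:\ |p|<1,\ a\in\HH^r,\ |a|=1\}.
\]
This is a manifold of solutions of $D\chi=G(\chi)$, of real dimension $4r+2$.

\medskip\noindent
(i) \emph{Every non-zero weak limit $\chi$ of a sequence $T_{g_n}\psi_n$ lies in $\M$.}
By invariance we may take $g_n={\rm id}$. Then $\psi_n\to\chi$ in $L^3$, so $D\chi=G(\chi)$, and $U_n^+\rightharpoonup V:=|\chi|^2$ in $L^2$.

Split $V=V_1+V_2$ with $\|V_1\|_2$ small and $V_2$ bounded. Then $(1-D^{-1}V_1)\chi$ is bounded, and $1-D^{-1}V_1$ is invertible on both $L^4$ and $L^8$. So $\chi\in L^8$, and $\chi$ is smooth by elliptic bootstrapping.

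Now fix a smooth $\phi$ in \eqref{BSineq}. We have $(D+U_n^-)^{-1}\to D^{-1}$ in the operator norm $L^{4/3}\to L^4$, and $D^{-1}$ is compact on $L^2$. In the limit, $V$ satisfies the hypothesis of Lemma \ref{nozero}. Hence $\chi=\chi_0a$, with $|a|=1$ and a nowhere vanishing spinor $\chi_0$ solving $D\chi_0=|\chi_0|^2\chi_0$. By \eqref{rep}, $\chi_0$ defines an immersed sphere with $H=1$, which is round by Hopf's theorem. So $V=b_p$ for some $p$, and $\chi\in\M$.

\medskip\noindent
(ii) \emph{Decomposition.}
Call two sequences $g_n,g_n'$ divergent if $g_n^{-1}g_n'$ leaves every compact set. In that case $T_{g_n'}T_{g_n}^{-1}\chi\to0$ in $L^2$, uniformly for $\chi$ in compact subsets of $\M$.

Suppose we have found $m\ge0$ mutually divergent sequences, with operators $T_1,\dots,T_m$, such that $T_i\psi\rightharpoonup a_i$ for constant unit vectors $a_i\in\HH^r$. The remainder $R:=\psi-\sum T_i^{-1}a_i$ satisfies $T_iR\rightharpoonup0$ for each $i$. If $\|R\|_4\not\to0$, then (B) gives a sequence $g_n$ for which $T_{g_n}R$ has a non-zero weak limit. It must diverge from the previous sequences, so $T_{g_n}\psi$ has the same limit. By (i), after composing $g_n$ with a fixed transformation, this limit is a constant unit vector.

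By \eqref{inter} the functions $|T_i^{-1}a_i|^2$ are asymptotically orthogonal in $L^2$. Their squared norms are $4\pi$, and their products with $|\psi|^2$ tend to $4\pi$. Bessel's inequality gives $4\pi m\le\liminf\|\psi\|_4^4$. So the process stops at some $m\ge1$, with $\|R\|_4\to0$.

\medskip\noindent
(iii) \emph{Estimate of the remainder.}
For a constant unit vector $a$ we claim that
\begin{equation}\label{nondeg}
\ker(D-G'(a))=T_a\M .
\end{equation}
The inclusion $\supset$ is clear. An element $\xi$ of the kernel solves $(D-1)\xi=2ua$, where $u$ is the pointwise real inner product of $\xi$ and $a$. By \eqref{alg}, $-\Delta\xi=2ua+2(x\nabla u)a$. Since $x\nabla u$ is imaginary, the product with $a$ gives $-\Delta u=2u$. So $u$ lies in a $3$-dimensional space. If $u=0$, then $\xi$ is a constant orthogonal to $a$. The kernel therefore has real dimension at most $3+(4r-1)$, which proves \eqref{nondeg}.

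Let $\Pi_i$ be the $L^2$-projection onto $T_{a_i}\M$. Near $(a_1,\dots,a_m)\in\M^m$, the maps
\[
(\chi_1,\dots,\chi_m)\mapsto\Big(\Pi_iT_i\Big(\psi-\sum_jT_j^{-1}\chi_j\Big)\Big)_{i=1,\dots,m}
\]
converge uniformly to the local diffeomorphism $(\Pi_i(a_i-\chi_i))_i$. By Brouwer's degree they have zeros with $\chi_i\to a_i$. For these zeros put
\[
\Psi_i:=T_i^{-1}\chi_i\in\M,\qquad \xi:=\psi-\sum_i\Psi_i .
\]
Then $\|\xi\|_4\to0$ and $\Pi_iT_i\xi=0$. Write $|\Psi_i|^2=b_{p_i}=:b_i$ and $\gamma_i:=\gamma_{p_i}$, and set
\[
\varepsilon:=\max_{i\ne j}\varepsilon(p_i,p_j),\qquad \kappa^2:=\max_{i\neq j}\int b_ib_j,\qquad \eta:=\kappa+\|h\|_2,
\]
with $\varepsilon=\kappa=0$ if $m=1$. We have $\varepsilon\to0$, and $\kappa^2=o(1)\,\varepsilon$ by \eqref{inter}.

Let $L:=D-\sum_iG'(\Psi_i)$. Since $G$ is cubic,
\[
|L\xi|\le|h||\psi|+C\Big(\sum_{i\ne j}|\Psi_i||\Psi_j|+|\xi|^2\Big)\Big(\sum_l|\Psi_l|+|\xi|\Big).
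\]
H\"older's inequality gives $\|L\xi\|_{4/3}\le C(\eta+\|\xi\|_4^2)$.

We also have $\|D\xi\|_{4/3}\le C\|L\xi\|_{4/3}$ for large $n$. Otherwise $\hat\xi:=\xi/\|D\xi\|_{4/3}$ satisfies $L\hat\xi\to0$ in $L^{4/3}$ along a subsequence. For $j\ne i$ we have $|T_i\Psi_j|^2\to0$ in $L^{4/3}$. So every weak limit of $T_i\hat\xi$ lies in $\ker(D-G'(a_i))$. It is annihilated by $\Pi_i$, and thus vanishes by \eqref{nondeg}. Rellich's theorem now gives $\|b_i\hat\xi\|_{4/3}=\||\chi_i|^2T_i\hat\xi\|_{4/3}\to0$ for each $i$. Hence $\|D\hat\xi\|_{4/3}\to0$, a contradiction.

Together with \eqref{Sob}, these two estimates give $\|\xi\|_4\le C\eta$. Therefore
\begin{equation}\label{UB}
U=B+e,\qquad B:=\sum_ib_i,\qquad\|e\|_2\le C\eta .
\end{equation}
This proves the first two assertions.

\medskip\noindent
(iv) \emph{The energy inequality.}
We test \eqref{BSineq} with $\Theta:=\sum_i\gamma_iq_i$, where the unit quaternions $q_i$ are still at our disposal. Put
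\[
\rho:=(U-D)\Theta=e\,\Theta+\sum_{i\ne j}b_j\gamma_iq_i,\qquad\text{so that}\quad\|\rho\|_{4/3}\le C\eta .
\]
With $A=D+U^-$ we have $U^+\Theta=A\Theta+\rho$. So \eqref{BSineq} reads $\langle A^{-1}\rho,A\Theta+\rho\rangle\le0$, that is,
\[
\langle\rho,\Theta\rangle\le-\langle A^{-1}\rho,\rho\rangle\le C\eta^2 .
\]
We expand the left side. First, $\int e|\Theta|^2=\int eB+O(\eta\kappa)$. Next, $\int b_j|\gamma_i||\gamma_l|\le\kappa^2$ whenever $i\ne j$ and $l\ne j$. With $E_{ij}:=(\gamma_i,D\gamma_j)=\overline{E_{ji}}$, we are left with
\begin{equation}\label{eB}
\int eB+\sum_{i\ne j}{\rm Re}\,(\bar q_iE_{ij}q_j)\le C\eta^2 .
\end{equation}
If $m\ge2$, relabel so that $\varepsilon=\varepsilon(p_1,p_2)$, and choose $q_1,q_2$ with $\bar q_1E_{12}q_2=|E_{12}|$. Then choose $q_j=\pm1$ for $j=3,\dots,m$ in turn, so that $\sum_{i<j}{\rm Re}\,(\bar q_iE_{ij}q_j)\ge0$. By \eqref{inter}, the sum in \eqref{eB} is at least $4\pi\varepsilon$. This is also true for $m=1$. Now \eqref{UB} and \eqref{eB} give
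\[
\|U\|_2^2=\|B\|_2^2+2\int eB+\|e\|_2^2\le4\pi m-8\pi\varepsilon+C\kappa^2+C\|h\|_2^2 .
\]
Since $\kappa^2=o(1)\,\varepsilon$, the last assertion follows.
\end{proof}

\section{Proofs of Theorems \ref{T1}--\ref{T3}}

\underline{Proof of Theorem \ref{T1}}

\medskip\noindent
In steps (i) and (ii), $U$ is an arbitrary weak solution. We put $W(t):=\|U(t)\|_2^2$ and $W_\infty:=\lim_{t\to\infty}W(t)$.

\medskip\noindent
(i) \emph{Convergence in $L^2$.}
We claim that for some $C$ and almost all large $t$,
\begin{equation}\label{LS}
W(t)-W_\infty\le C\|\partial_tU(t)\|_2^2 .
\end{equation}
Otherwise there are times $t_n\to\infty$ at which the equation holds and $W(t_n)-W_\infty>n\|h_n\|_2^2$, where $h_n:=-\partial_tU(t_n)$. Then $h_n\to0$. Along a subsequence, Proposition \ref{Loj} gives $W_\infty=4\pi m$ and $W(t_n)-W_\infty\le C\|h_n\|_2^2$, a contradiction.

By \eqref{LS} and \eqref{energy}, $W(t)-W_\infty$ decays exponentially. Moreover,
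\[
\int_t^{t+1}\|\partial_tU\|_2\,dt'\le(W(t)-W_\infty)^{1/2}.
\]
So $U(t)$ converges exponentially fast in $L^2$ to some $U_\infty$.

Apply Proposition \ref{Loj} once more, at times $t_n\to\infty$ with $\partial_tU(t_n)\to0$. Then $\sum_ib_{p_{i,n}}$ converges strongly in $L^2$, so the functions $b_{p_{i,n}}^2$ are equi-integrable. Hence no $p_{i,n}$ approaches the unit sphere. As their mutual distances diverge, $m=1$ and $U_\infty=b_p$. After one fixed M\"obius reparametrization we may assume that $U_\infty=1$.

\medskip\noindent
(ii) \emph{Smooth convergence.}
Write $\partial_tU=-U\pm|\psi|^2$. By Duhamel's formula, a bound for $|\psi|^2$ in some $L^q$ or $H^s$, uniform for large times, gives such a bound for $U$. By \eqref{energy}, $\|\psi\|_4$ is bounded. Since $W^{1,8/5}\subset L^8$,
\[
\|\psi\|_8\le C\|U\psi\|_{8/5}\le C\|U-1\|_2\|\psi\|_8+C\|\psi\|_4 .
\]
So $\|\psi\|_8$ is bounded for large $t$, and therefore so is $\|U\|_4$. Then $D\psi$ is bounded in $L^{8/3}$, so $\psi$ and hence $U$ are bounded in $L^\infty$. Now \eqref{e2} and induction on $s$ bound $U$ in every $H^s$. By interpolation with (i), $U(t)\to1$ exponentially fast in every $C^k$.

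For large $t$ the potential therefore lies in $\Gamma'$, and it solves \eqref{ODE} by Lemma \ref{tan}. The spinor in its kernel with mean value $1$ converges to $1$ exponentially fast in every $C^k$. By \eqref{rep}, the corresponding immersions with $\int f_t=0$ converge in the same way to the inclusion of $\Sp$. In particular they are eventually embedded and strictly convex.

\medskip\noindent
(iii) \emph{Mean convex initial data.}
Let $f_0$ be as in the theorem, and $U_0:=U_{f_0}\ge0$. If $f_0$ is embedded, then $U_0\in\Gamma$ by Lemma \ref{emb}.

In the other case we use the following observation. For smooth $V>0$, conformal covariance turns the Dirac eigenvalue problem of $V^2g_{\Sp}$ into $D\phi=cV\phi$. The functions $c\mapsto\lambda_j(cV)$ are strictly decreasing. Hence
\begin{equation}\label{first}
cV\in\Gamma\iff c\text{ is the first positive Dirac eigenvalue of }V^2g_{\Sp}.
\end{equation}
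For $V=U_0$ the number $1$ is an eigenvalue, by \eqref{rep}. It is the first one by (C), applied to the flat ball bounded by $f_0$. So again $U_0\in\Gamma$.

By Lemmata \ref{BS} and \ref{nozero}, every non-negative element of $\Gamma$ lies in $\Gamma'$ and has a nowhere vanishing spinor. Proposition \ref{exist} gives a weak solution starting at $U_0$. For small $t>0$ it solves \eqref{ODE} with $\overline H|\psi|^2>0$, so
\[
U(t)=e^{-t}U_0+\int_0^te^{t'-t}\,\overline H|\psi|^2\,dt'>0 .
\]
As long as $U$ is positive it stays in $\Gamma'$ and satisfies $\partial_tU\ge-U$. So it is positive for all $t>0$. Thus it is the unique global solution of \eqref{ODE}, and its spinors never vanish. By \eqref{rep} it defines a smooth solution of \eqref{CWF} with $H>0$, unique up to similarities. Convergence follows from (i) and (ii). The surfaces are Alexandrov immersed by Theorem \ref{T3}, whose proof below does not use the flow. \qed

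\bigskip\noindent
\underline{Proof of Theorem \ref{T2}}

\medskip\noindent
Part 1) follows from Lemma \ref{emb} and Proposition \ref{exist}. Part 2) follows from \eqref{energy} and steps (i) and (ii) above. If $\W(f_0)<16\pi$, then \eqref{energy} and (A) keep every weak solution in $\Gamma'$. By Lemma \ref{tan} it is the unique solution of \eqref{ODE}. Its kernel depends smoothly on $t$, and \eqref{rep} gives part 3). \qed

\bigskip\noindent
\underline{Proof of Theorem \ref{T3}}

\medskip\noindent
(i) By uniformization, every metric on $\Sp$ is isometric to some $V^2g_{\Sp}$. Part 1) now follows from \eqref{first} and Lemmata \ref{BS} and \ref{nozero}.

\medskip\noindent
(ii) We saw above that the potential of an Alexandrov immersion with $H>0$ lies in $\Gamma$. By \eqref{first}, exactly one positive multiple of $V$ lies in $\Gamma$. By part 1) and \eqref{rep}, it belongs to an unbranched immersion which is unique up to similarity. It remains to show that this is an Alexandrov immersion. The argument is of the kind used for mean convex Alexandrov immersions in \cite{An,LM}.

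Apply the same construction to $1-s+sV$ for $s\in[0,1]$. By simplicity we obtain a smooth family of immersions $f^s$ with $H>0$, and $f^0$ is round. Choose $\varrho>0$ so that all their principal curvatures have modulus less than $1/\varrho$.

Suppose that $f^s$ extends to an immersion of a closed ball $M$, and give $M$ the induced flat metric. Let $\ell$ be the supremum of the widths for which the inner normal collar of $\partial M$ is embedded in $M$. We claim that $\ell\ge\varrho$.

If $\ell<\varrho$, there are no focal points up to distance $\ell$. So two sheets of the parallel surface at distance $\ell$ touch from opposite sides. Write them as graphs $u_1\ge u_2$ over the common tangent plane, with their collars above $u_1$ and below $u_2$. Their principal curvatures are $\kappa_i/(1-\ell\kappa_i)\ge\kappa_i$, where the $\kappa_i$ are those of $f^s$. So both sheets have positive mean curvature, and $\Delta u_1<0<\Delta u_2$ at the contact point. This is impossible at a minimum of $u_1-u_2$, which proves the claim.

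Attach an outer collar of width $\varrho$ to $M$. Let $|s'-s|$ be smaller than a suitable constant independent of $s$. Then $f^{s'}$ is, up to reparametrization, a normal graph over $f^s$ of height less than $\varrho$. It therefore bounds a ball in the enlarged manifold, and is an Alexandrov immersion. After finitely many such steps from $s=0$ we reach $s=1$. \qed

\end{document}
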